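\documentclass[twocolumn,aps,prl]{revtex4}
\usepackage{amssymb,amsmath}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\poly}{\mathrm{poly}}
\begin{document}
\title{Doubly efficient quantum private queries from one-way functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a quantum protocol for retrieving a record from a classical database held by one untrusted server. Both the communication and the running time of each query are polylogarithmic in the size of the database. Earlier quantum private queries with such costs offer only a chance of catching a curious server, and they need answers that the user can verify. Here the database is arbitrary, an efficient server learns nothing about the query even if he is willing to be caught, and the user obtains one record per query. The only cryptographic assumption is the existence of quantum-secure one-way functions. The server prepares a quantum random access memory once and sends one short message, after which any polynomial number of queries can be made. The known protocol with comparable communication under this assumption takes linear time for every query.
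\end{abstract}
\maketitle

A user, Alice, wants the $j$th of $N$ records held by a server, Bob. She wants to conceal $j$ ({\em user privacy}), and he wants to conceal the other records ({\em data privacy}). The first requirement defines private information retrieval~\cite{PIR}, and the two together define its symmetric version~\cite{SPIR}. The quantum private query (QPQ) of Giovannetti, Lloyd and Maccone~\cite{GLM} addresses both with $O(\log N)$ exchanged qubits and two calls to a quantum random access memory (qRAM)~\cite{qram}, and it discloses at most two records. Its user privacy is cheat sensitive: if Bob is caught with probability at most $\epsilon$, he retains $O(\epsilon^{1/4}\log N)$ bits about $j$~\cite{GLM2}. However, he can learn $j$ completely at a constant risk, and the analysis assumes that each query has a unique answer which Alice can check. H\"anggi and Winkler~\cite{HW} showed that, without this assumption, Bob can attack QPQ undetected by keeping his database in superposition, and that no cheat sensitive protocol protects both parties unconditionally. Even unconditional user privacy alone requires linear communication~\cite{BB,anchor}, unless the server is restricted~\cite{LeGall,anchor}.

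A computational assumption is therefore needed. Ananth, Bhardwaj and Gulati~\cite{ABG} recently observed that one-way functions suffice for polylogarithmic quantum communication. Their protocol uses distributed point functions, which the server evaluates over the whole database at each query, so it does not recover the running time of QPQ. Protocols in which both costs are small after a preparation by the server are called {\em doubly efficient}. A classical one is known under the ring learning-with-errors assumption~\cite{LMW}, but no classical protocol with sublinear total communication can be built from one-way functions used as a black box~\cite{DMO}. Oblivious RAM~\cite{ORAM} and secret-key retrieval~\cite{BM} do rely only on one-way functions, but Alice must first process the entire database.

In this paper we obtain a doubly efficient protocol from one-way functions, with full privacy in place of cheat sensitivity. Let $\lambda$ be a security parameter, with $N$ bounded by an arbitrary polynomial in $\lambda$. An adversary is {\em efficient} if it is a quantum circuit of polynomial size with an arbitrary initial state. As in Ref.~\cite{GLM}, records are bits, operations are noiseless, and running time counts gates and qRAM calls.

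{\bf Theorem.} {\em Fix an integer $c\geq1$, and assume one-way functions secure against efficient adversaries. There is a protocol, with no trusted setup, such that:

(i) Bob prepares his memory once, in time $N^{1+1/c}\poly(\lambda,\log N)$, and sends Alice $\lambda$ qubits.

(ii) Each query then takes $\poly(\lambda,\log N)$ communication and time for both parties. If they are honest, it fails with negligible probability.

(iii) No efficient Bob can distinguish two equally long sequences of polynomially many queries with non-negligible advantage. He may deviate arbitrarily, also during the preparation, and he sees whether and when Alice aborts.

(iv) The view of an efficient Alice after $r$ queries can be simulated from $r$ records.

Given a public collapsing hash function, Bob's memory can moreover be classical, read-only and common to all users, who store nothing between queries.}

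To our knowledge this is the first doubly efficient protocol based on symmetric-key assumptions in which the total communication, preparation included, is polylogarithmic. Compared with Ref.~\cite{ABG}, Bob's work per query drops from linear to polylogarithmic in $N$ under the same assumption.

The idea is to separate the two ways in which Bob can learn an address. He can keep a trace of the address register, or he can notice which record Alice has measured. The first is limited by hiding the true address among entangled test queries, in the spirit of Refs.~\cite{GLM,GLM2}. The remaining leak is made exponentially small by splitting $j$ into shares, as in multi-server retrieval~\cite{PIR,BIM}, and fetching them one after another. The second is prevented by making Bob commit to his memory, which enforces cryptographically the ``anchoring'' to a classical database that Aharonov {\em et al.}~\cite{anchor} postulate. The commitment is the quantum tree of Gunn, Ju, Ma and Zhandry~\cite{GJMZ}, which builds on Ref.~\cite{CM}. We open it at a superposition of addresses and then close it again, so that one tree serves all queries.

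We first describe the protocol and two variants. We then analyze its security, starting from simple attacks, and end with a comment on the memory it requires.

To prepare the database $A_0,\dots,A_{N-1}$, with $N\geq2$ a power of two, Bob encodes it as a polynomial. Let $h$ be the smallest power of two with $h\geq(2\lambda\log N)^c$, and put
\begin{equation}
\begin{gathered}
m=\lceil\log N/\log h\rceil,\qquad L=(11mh)^2,\\
k=\lambda m(h-1)+1 .
\end{gathered}
\end{equation}
Let $q$ be the smallest power of two exceeding $k$, so that $q\leq2\lambda mh\leq h^{1+1/c}$. We take $\lambda$ large enough that $q\leq2^\lambda$. Identify the indices $j$ with points of a grid $I^m$, where $I\subset\mathbb F_q$ has $h$ elements. Interpolating one variable at a time, Bob tabulates a polynomial $C:\mathbb F_q^m\to\mathbb F_q$ of degree less than $h$ in each variable, with $C(j)=A_j$. The table has
\begin{equation}
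2^n\equiv q^m\leq(Nh)^{1+1/c}\label{size}
\end{equation}
entries, whose addresses we write as $n$-bit strings.

Next he commits to the table. One-way functions give a pseudorandom generator $G:\{0,1\}^\lambda\to\{0,1\}^{4\lambda}$ and a pseudorandom function~\cite{PRG}. Let $\sigma_w$, with $w\in\{0,1\}^{4\lambda}$, be the Pauli operators on $2\lambda$ qubits. For a $\lambda$-qubit key $K$ and a $2\lambda$-qubit register $M$, define
\begin{equation}
W=\sum_s\proj{s}_K\otimes(\sigma_{G(s)})_M,\qquad V=W\ket{+}_K ,\label{V}
\end{equation}
where $\ket{+}$ is the uniform superposition. Thus $V$ is an isometry from $M$ to $KM$. Bob assigns a $\lambda$-qubit register $K_v$ to each binary string $v$ of length at most $n$. Each leaf $K_y$ starts in $\ket{C(y)}$, and all other registers start in $\ket{+}$. The pair $M_v=K_{v0}K_{v1}$ is one cell of his memory. He applies $W$ to every $K_vM_v$, children before parents, and sends Alice the root $K\equiv K_\emptyset$. She never returns it. Together with Eq.~(\ref{size}), this gives (i).

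To open the address $y=y_1\cdots y_n$, Bob lends Alice the cells along its path in a reply register $R=R_1\cdots R_n$, where $R_i$ holds $M_{y_1\cdots y_{i-1}}$. Write $K_0^y=K$, and let $K_i^y$ be the half of $R_i$ selected by the bit $y_i$, so that $K_n^y$ is the leaf. Let $W_i^y$ and $V_i^y$ be the operators (\ref{V}) with key $K_{i-1}^y$ and target $R_i$. Valid replies are defined by
\begin{equation}
V^y=V_1^y\cdots V_n^y,\qquad\Pi^y=V^yV^{y\dagger}.
\end{equation}
Alice keeps the address in a register $P$. She {\em checks} a reply by applying
\begin{equation}
1+(X_F-1)\otimes\sum_y\proj{y}_P\otimes\Pi^y\label{check}
\end{equation}
and measuring only the fresh flag qubit $F$, which must have flipped. This is efficient: controlled on $P$, she undoes $W_1^y,\dots,W_n^y$ in this order, flips $F$ if all $n$ keys are in $\ket{+}$, and reapplies the $W_i^y$ in reverse order. She {\em reads} a reply in the same way, measuring the leaf in place of flipping $F$.

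\begin{figure}[t]
\hrule
\begin{enumerate}
\item Alice prepares two $n$-qubit registers $PQ$. In a test round their state is $\ket{\Phi}=2^{-n/2}\sum_y\ket{y}\ket{y}$. In the data round it is $\ket{x}\ket{x}$. She sends $Q$.
\item Controlled on $Q$, Bob swaps the cells of the addressed path into $R$. He sends $R$.
\item Alice checks $R$ and aborts if the check fails. In the data round she also reads it. She returns $R$.
\item Bob swaps the cells back and returns $Q$.
\item In a test round, Alice measures whether $PQ$ is in $\ket{\Phi}$ and aborts if it is not. In the data round, she discards $PQ$ and announces that the lookup is over.
\end{enumerate}
\hrule
\caption{One round. To look up the address $x$, Alice secretly picks $\ell$ uniformly in $\{1,\dots,L\}$ and runs $\ell-1$ test rounds followed by one data round. An abort is public and ends all further interaction.}\label{fig}
\end{figure}

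Figure~\ref{fig} shows a {\em lookup} of one table entry. To query the record $j$, Alice draws $\beta_1,\dots,\beta_\lambda$ independently and uniformly from $\mathbb F_q^m$, and sets
\begin{equation}
\gamma(z)=j+\beta_1z+\dots+\beta_\lambda z^\lambda .
\end{equation}
She looks up the points $x^{(i)}=\gamma(z_i)$ in sequence, where $z_1,\dots,z_k$ are fixed, distinct and nonzero. The polynomial $C(\gamma(z))$ has degree less than $k$, so she can interpolate $C(\gamma(0))=A_j$. Any $\lambda$ of the points are independent and uniform, because the corresponding matrix $(z_i^s)_{1\leq s\leq\lambda}$ is invertible.

Suppose both parties are honest. Two of Bob's operators $W$ share a register only if they belong to a parent and its child. For any $y$, we may thus regard those on the path of $y$ as applied last. Undoing them leaves the keys on the path in $\ket{+}$ and the leaf in $\ket{C(y)}$. Hence every check and test succeeds, Alice reads the correct value, and each round restores the tree exactly. A query has at most $kL\leq121\lambda(mh)^3$ rounds. Each uses $2n+4n\lambda$ exchanged qubits, $2n$ qRAM calls and $\poly(\lambda,n)$ gates. This gives (ii).

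The protocol admits two modifications. The first provides data privacy by a standard method~\cite{OPRF}. Before the preparation, Bob replaces each $A_j$ by $A'_j=A_j\oplus f_\kappa(j)$, where $f_\kappa$ is a pseudorandom function with a secret key $\kappa$. Each query then begins with a secure two-party computation in which Bob inputs $\kappa$, Alice inputs $j$, and only Alice receives $f_\kappa(j)$. Here we use the theorem of Refs.~\cite{BCKM,GLSV}: given quantum-secure one-way functions and quantum communication, any classical two-party circuit can be evaluated at a cost polynomial in its size and in $\lambda$, with sequentially composable simulation security against either party being malicious. The added cost per query is $\poly(\lambda,\log N)$.

The second modification uses a hash function $H:\{0,1\}^{2\lambda}\to\{0,1\}^\lambda$ drawn publicly from a {\em collapsing} family~\cite{Unruh}. This means that an efficient adversary who supplies a string $z$ and a register supported on $H^{-1}(z)$ cannot tell whether the register is measured before he gets it back. Bob now builds the classical Merkle tree $K_v=H(M_v)$ and announces its root at the start of each query. In steps 2 and 4 he adds the cells to $R$ modulo two, starting from a blank $R$. The projector $\Pi^y$ selects the basis states with $H(R_i)=K_{i-1}^y$ for all $i$. Correctness and costs are as before.

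Two simple attacks on the basic protocol show what the security proof must handle. Suppose first that Bob measures $Q$. In a test round he then passes with probability at most $2^{-n}$. But he can wait for round $L$, which is certainly the data round if it occurs. He thus learns an address with probability $1/L$ at no risk. This is why Alice uses a curve: he needs more than $\lambda$ of its points. Suppose instead that Bob commits to a superposition of tables and otherwise behaves honestly, as in Ref.~\cite{HW}. He passes every test, and Alice's readings collapse the entries she wants. We must show that he cannot locate the collapse, although Alice goes on using the root and he sees the results of her checks.

Now consider a general attack. Call the protocol {\em blind} if Alice omits all readings. We prove that the blind protocol is private against any Bob, and then that an efficient Bob cannot tell it from the real one. The values Alice reads affect only her private output.

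A blind lookup of $x$, averaged over $\ell$, is a channel $\mathcal M^x$ on the system formed by Bob's memory, the root $K$ and the abort flag. The state of this system is arbitrary, which accounts for a dishonest preparation.

{\bf Lemma 1.} {\em There is a completely positive, trace non-increasing map $\Gamma$, independent of $x$, such that for uniform $x$ and every Hermitian operator $\tau$,}
\begin{equation}
\mathbb E_x\|(\mathcal M^x-\Gamma)(\tau)\|_1\leq\frac{2}{\sqrt L}\,\|\tau\|_1 .\label{weak}
\end{equation}

{\em Proof.} Let $\Gamma_\ell$ be the sum of two branches of a run consisting only of test rounds. In the first, Alice aborts before round $\ell$. In the second, Bob passes $\ell$ rounds and she then announces the end of the lookup. Let $\Gamma=L^{-1}\sum_\ell\Gamma_\ell$. By splitting $\tau$ into positive and negative parts, we may assume it is a state. Let $p_\ell$ be the probability of no abort up to the end of $\ell$ test rounds.

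Fix the position $\ell$ of the data round, and call the resulting channel $\mathcal M_\ell^x$. The branch that aborts before round $\ell$ is the same in $\mathcal M_\ell^x$ and $\Gamma_\ell$. In round $\ell$, the register $P$ is used only as a control. Choosing $x$ uniformly is therefore equivalent to preparing $\ket{\Phi}$ and measuring $P$ at the end of the round. Until that measurement, the round is identical to a test round.

Let $\ket{\psi}$ purify the branch that reaches round $\ell$, taken just before $P$ is measured. Let $\ket{g}$ be its projection on the event that the check succeeded and $PQ$ is in $\ket{\Phi}$. Their squared norms are $p_{\ell-1}$ and $p_\ell$, so
\[
\big\|\proj{\psi}-\proj{g}\big\|_1\leq2\big\|\ket{\psi}-\ket{g}\big\|=2\sqrt{p_{\ell-1}-p_\ell}.
\]
Now measure $P$, keep the outcome $x$, end the lookup and discard the purifying system. This cannot increase the trace norm. Since $\ket{g}$ has $\ket{\Phi}_{PQ}$ as a tensor factor, it yields a uniform $x$ in product with the second branch of $\Gamma_\ell(\tau)$. Hence
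\[
\mathbb E_x\|(\mathcal M_\ell^x-\Gamma_\ell)(\tau)\|_1\leq2\sqrt{p_{\ell-1}-p_\ell}.
\]
Average over $\ell$ and use the Cauchy--Schwarz inequality with $\sum_\ell(p_{\ell-1}-p_\ell)\leq1$. $\square$

We amplify this bound by an expansion like those used for fault paths and for indistinguishability amplification~\cite{amp}. It must be stopped early, because Eq.~(\ref{weak}) applies only to a uniform address that is independent of $\tau$.

{\bf Lemma 2.} {\em From any initial state, blind queries for $j$ and $j'$ produce states at trace distance at most $2^{-\lambda}$.}

{\em Proof.} Let $\mathcal M_i$ be the channel of the $i$th lookup, at the point $x^{(i)}$. By Lemma 1, write $\mathcal M_i=\Gamma^{(i)}+\Delta_i$, where only $\Delta_i$ depends on $x^{(i)}$. Substitute this in $\mathcal M_k\cdots\mathcal M_1$ for $i=1,2,\dots$ in turn, and stop expanding a term as soon as it contains $\lambda$ factors $\Delta$.

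A term with fewer than $\lambda$ such factors is fully expanded. It depends on fewer than $\lambda$ points, so its average over the curve is independent of $j$.

There are $\binom{k}{\lambda}$ other terms, one for each set $i_1<\dots<i_\lambda$ of positions of the factors $\Delta$. Apply one of them to the initial state. For every curve, the channels after position $i_\lambda$ do not increase the trace norm, so we may drop them. What is left depends only on $x^{(i_1)},\dots,x^{(i_\lambda)}$, which are independent and uniform. Average over these points from last to first, using Eq.~(\ref{weak}) each time. As the maps $\Gamma^{(i)}$ do not increase the trace norm, the mean norm of the term is at most $(2/\sqrt L)^\lambda$. The averaged output therefore differs from an operator independent of $j$ by at most
\[
\binom{k}{\lambda}\Big(\frac{2}{\sqrt L}\Big)^\lambda\leq\Big(\frac{2ek}{\lambda\sqrt L}\Big)^\lambda\leq\Big(\frac{2e}{11}\Big)^\lambda\leq2^{-\lambda}
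\]
in trace norm. The claim follows by the triangle inequality, since trace distance is half the trace norm. $\square$

We turn to the readings. Let $\nu$ be the largest advantage in distinguishing $G(s)$ from a uniform string, over circuits with arbitrary initial states and of the size used in the reductions below. That size is polynomial in the size of Bob, the number $r$ of queries, $\lambda$ and $\log N$. Thus $\nu$ is negligible.

Gunn {\em et al.}~\cite{GJMZ} showed that their commitments remain binding under suitable repeated access to the committed message. We need a quantitative form of this principle, which we prove directly. It says that a party without the key might as well act on half of an unrelated maximally entangled state, again denoted by $\ket{\Phi}$.

{\bf Lemma 3.} {\em Let $V$ be as in Eq.~(\ref{V}). Let $U_0,\dots,U_T$ and $u_1,\dots,u_T$ be unitaries on $M$ and a further system $B$, not including $K$, with the $U_a$ efficient. Take two new registers $D,E$ of the size of $M$. Let $U'_a$ be $U_a$ acting on $D$ in place of $M$, and put
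\[
\hat u_a=1+V(u_a-1)V^\dagger,\quad u'_a=1+\proj{\Phi}_{DE}\otimes(u_a-1).
\]
Then the operators on $MB$ given by
\begin{align*}
Y&=V^\dagger U_T\hat u_TU_{T-1}\cdots\hat u_1U_0V,\\
Y'&=\bra{\Phi}U'_Tu'_TU'_{T-1}\cdots u'_1U'_0\ket{\Phi}_{DE}
\end{align*}
satisfy $\|Y-Y'\|\leq\delta\equiv4(T+1)(T+2)\nu$ in operator norm.}

{\em Proof.} For $0\leq b<a\leq T+1$, let $U=U_{a-1}\cdots U_b$ and let $U'$ be its primed version. Then
\begin{align*}
\mathsf S_{ab}&\equiv V^\dagger UV=\mathbb E_s\,\sigma_{G(s)}^\dagger U\sigma_{G(s)},\\
\mathsf S'_{ab}&\equiv\bra{\Phi}U'\ket{\Phi}=1_M\otimes\frac{\mathrm{Tr}_MU}{2^{2\lambda}}=\mathbb E_w\,\sigma_w^\dagger U\sigma_w .
\end{align*}
Choose unit vectors with $\bra{\phi}(\mathsf S_{ab}-\mathsf S'_{ab})\ket{\chi}=\|\mathsf S_{ab}-\mathsf S'_{ab}\|$. Given a string $w$, a distinguisher starts from $(\ket{0}\ket{\phi}+\ket{1}\ket{\chi})/\sqrt2$, applies $\sigma_w^\dagger U\sigma_w$ controlled on the first qubit, and tests that qubit for $\ket{+}$. It accepts with probability $(1+\mathrm{Re}\bra{\phi}\sigma_w^\dagger U\sigma_w\ket{\chi})/2$. Therefore
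\begin{equation}
\|\mathsf S_{ab}-\mathsf S'_{ab}\|\leq2\nu .\label{prg}
\end{equation}

Let $\mathsf Y_{ab}=V^\dagger U_{a-1}\hat u_{a-1}\cdots\hat u_{b+1}U_bV$, and define $\mathsf Y'_{ab}$ likewise. These have norm at most one, because $\hat u_a$ and $u'_a$ are unitary. Regard $\mathsf S,\mathsf S',\mathsf Y,\mathsf Y'$ as strictly lower triangular block matrices, and put $\mathsf J=\mathrm{diag}(0,u_1-1,\dots,u_T-1,0)$. Expanding each $\hat u_a$ gives the finite sum $\mathsf Y=\mathsf S+\mathsf{SJS}+\cdots=(1-\mathsf{SJ})^{-1}\mathsf S$. In the same way $\mathsf Y'=\mathsf S'(1-\mathsf{JS}')^{-1}$, with the same $\mathsf J$. Hence
\begin{align*}
\mathsf Y-\mathsf Y'&=(1-\mathsf{SJ})^{-1}(\mathsf S-\mathsf S')(1-\mathsf{JS}')^{-1}\\
&=(1+\mathsf{YJ})(\mathsf S-\mathsf S')(1+\mathsf{JY}').
\end{align*}
Every block of the two outer factors has norm at most 2. The block $(T+1,0)$ of this identity expresses $Y-Y'$ as a sum of $\binom{T+2}{2}$ terms, each of norm at most $8\nu$ by Eq.~(\ref{prg}). $\square$

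We apply Lemma 3 once per level along the path of a fixed address $x$. Let $\Pi_i^y$ be the projector on the range of $V_{i+1}^y\cdots V_n^y$. It acts only on $K_i^yR_{i+1}\cdots R_n$, with $\Pi_0^y=\Pi^y$ and $\Pi_n^y=1$. An {\em $i$-check} is a unitary
\begin{equation}
1+\Lambda\otimes(X_F-1)\otimes\!\!\sum_{y:\,y_1\cdots y_i=x_1\cdots x_i}\!\!\proj{y}_P\otimes\Pi_i^y ,\label{icheck}
\end{equation}
where $\Lambda$ is an efficiently measurable projector on registers other than $P,F,K,R$. An {\em $i$-circuit} is a product of $T$ such checks and of efficient unitaries that do not act on $K_i^x$. Alice's check (\ref{check}), controlled on her not having aborted, is a 0-check.

{\bf Lemma 4.} {\em For any 0-circuit $\mathcal U_0$, the operator $V^{x\dagger}\mathcal U_0V^x$ is within $n\delta$ in norm of an operator that acts as the identity on the leaf $K_n^x$.}

{\em Proof.} Let $\mathcal U_i$ be an $i$-circuit with $i<n$, and put $V=V_{i+1}^x$. Every $y$ in the sum (\ref{icheck}) has $V_{i+1}^y=V$, so $\Pi_i^y=V\Pi_{i+1}^yV^\dagger$. Each $i$-check is thus of the form $\hat u$, where $u$ is given by (\ref{icheck}) with $\Pi_{i+1}^y$ in place of $\Pi_i^y$. Lemma 3, with key $K_i^x$ and $M=R_{i+1}$, gives
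\begin{equation}
\big\|V_{i+1}^{x\dagger}\,\mathcal U_iV_{i+1}^x-\bra{\Phi}\mathcal U_{i+1}\ket{\Phi}\big\|\leq\delta ,\label{step}
\end{equation}
where $\mathcal U_{i+1}$ is the product of the primed operators.

We claim that $\mathcal U_{i+1}$ is an $(i+1)$-circuit. The $U'_a$ do not act on $R_{i+1}$, which contains $K_{i+1}^x$. Each $u'_a$ is the product of two unitaries, controlled on disjoint sets of values of $P$. The one with $y_{i+1}=x_{i+1}$ is an $(i+1)$-check, with $\Lambda\otimes\proj{\Phi}_{DE}$ in place of $\Lambda$. The one with $y_{i+1}\neq x_{i+1}$ is efficient, and within $R_{i+1}$ it acts only on the half other than $K_{i+1}^x$. This proves the claim. The circuit size grows by an additive $T\,\poly(\lambda,n)$ plus the cost of measuring the original projectors $\Lambda$, so it remains polynomial over all $n$ levels.

Chain Eq.~(\ref{step}) for $i=0,\dots,n-1$, with a new pair $DE$ each time. Compression by isometries does not increase the norm, so $V^{x\dagger}\mathcal U_0V^x$ is within $n\delta$ of $\bra{\Phi}^{\otimes n}\mathcal U_n\ket{\Phi}^{\otimes n}$. Since $\Pi_n^y=1$, no factor of $\mathcal U_n$ acts on $K_n^x$. $\square$

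We can now prove (iii). Let Bob output a bit after $r$ queries. Fix Alice's curves and positions $\ell$, and remove her $rk$ readings one at a time, from the last to the first. Consider the removal of a reading at the address $x$. If Alice has aborted before it, nothing changes. Otherwise the check has just succeeded, so the unnormalized state is $V^x\xi V^{x\dagger}$ with $\mathrm{Tr}\,\xi\leq1$. The reading replaces $\xi$ by a state $\xi'$ in which the leaf is dephased.

Defer all later measurements, so that the rest of the experiment is a unitary $\mathcal E$, whose ancillas we include in $\xi$. No readings remain, so $\mathcal E$ acts on $K$ only through at most $rkL$ checks. Let $Z$ be the $\pm1$ observable of Bob's output. Checks are their own inverses, so $\mathcal U_0=\mathcal E^\dagger Z\mathcal E$ is a 0-circuit with $T\leq2rkL$. An operator that is the identity on the leaf has the same expectation in $\xi$ and $\xi'$. Lemma 4 therefore gives
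\[
\big|\mathrm{Tr}[(\xi-\xi')V^{x\dagger}\mathcal U_0V^x]\big|\leq2n\delta ,
\]
and Bob's output probability changes by at most $n\delta$.

Summing over the readings and averaging over Alice's choices, the real and blind protocols differ by at most $rkn\delta$. In the blind protocol, Lemma 2 lets us change the $r$ indices one at a time. Bob's advantage in distinguishing any two sequences of queries is thus at most
\begin{equation}
r\,2^{-\lambda}+32\,rkn\,(rkL+1)^2\,\nu ,\label{main}
\end{equation}
which is negligible. No condition on his probability of passing the tests appears in this bound. If $G$ is subexponentially secure, Eq.~(\ref{main}) allows $\lambda$ to be polylogarithmic in $N$ against any Bob of size $\poly(N)$.

It remains to treat the two variants. For the first, the theorem of Refs.~\cite{BCKM,GLSV} lets us replace each two-party computation by an ideal one and the dishonest party by its simulator. An ideal computation tells Bob nothing, and the simulated Bob is efficient, so (iii) is preserved. Against a dishonest Alice, we further replace $f_\kappa$ by a random function, which changes her view negligibly. The string $A'$ is then uniform, and the ideal computation on her input $j$ returns $A'_j\oplus A_j$. A simulator reproduces this exactly by drawing $A'$ itself, running the honest Bob on it, and asking for the single record $A_j$ at each query. This proves (iv).

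For the second variant, Lemmas 1 and 2 hold unchanged, since their proofs do not use the form of $\Pi^y$. After a successful check in a data round, insert measurements of $R_1,\dots,R_n$, one at a time in this order. When the measurement of $R_i$ is inserted, that register is supported on the preimages of $K_{i-1}^x$, which is already classical. By the collapsing property, each insertion changes Bob's output probability negligibly, whether or not a reading follows. Once all of $R$ is measured, the reading has no effect. The real and blind protocols are thus again indistinguishable, which gives (iii). A compressing collapsing hash function is collision resistant~\cite{Unruh} and hence one-way, so the first modification applies too. This completes the proof of the theorem.

Finally, we comment on Bob's memory. The version based on one-way functions needs one tree for each user and a qRAM whose cells hold quantum states. The hash version needs only the qRAM for classical data used by QPQ~\cite{GLM,qram}. In both cases the memory has size $N^{1+1/c}\poly(\lambda,\log N)$, and only the work per query is polylogarithmic. A costly preparation is to be expected: Hoover, Persiano and Yeo~\cite{HPY} show that, in the random oracle model with setup independent of the database, sublinear communication forces the server to make oracle queries of total size $\Omega(N)$. The protocol above shows that this price need be paid only once. Its polynomial overheads and its number of rounds are much larger than those of QPQ. Reducing them, and sharing one memory among all users under one-way functions alone, remain open.

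\end{document}
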